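\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Om}{\Omega}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dz}{\,{\rm d}z}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dpi}{\,{\rm d}\pi}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\par\medskip\noindent{\it #1}}

\title[The sharp range of global gradient estimates]
{The sharp range of global gradient estimates for parabolic and elliptic equations of $p$-Laplacian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary 35K92, 35J92, 35B65; Secondary 35D30, 46E30}

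\keywords{Nonlinear Calder\'on-Zygmund theory, very weak solutions, higher integrability, Lorentz regularity, obstacle problems, laminates}

\begin{abstract}
We study equations and systems of the form
$$
u_t-\dv\big(\kappa(x,t)|Du|^{p-2}Du\big)=-\dv\big(|F|^{p-2}F\big),
$$
and their stationary versions, in convex domains. Here $p\neq2$ and $\kappa$ is measurable with $0<\nu\le\kappa\le L$. We prove that, for $\gamma>\max\{1,p-1\}$, the estimate $\|Du\|_{L^\gamma}\le c\|F\|_{L^\gamma}$ holds for all such $\kappa$ if and only if
$$
\frac L\nu\Big(\frac{\gamma-1}{\gamma-p+1}\Big)^{p-2}<\Big(\frac{\gamma}{|p-\gamma|}\Big)^{p}.
$$
The constant depends neither on the dimension nor on the domain. For the $p$-Laplacian this determines the exact range in which the conjectures of Iwaniec and of Iwaniec and Sbordone are true. In particular, we find the least Sobolev exponent for which very weak $p$-harmonic functions have locally finite energy.
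\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}\label{sec_intro}

This paper is about the {\it exact} range of the global gradient estimates for the Cauchy-Dirichlet problem
\begin{equation}\label{problem}
\begin{cases}
u_t-\dv\big(\kappa(x,t)|Du|^{p-2}Du\big)=-\dv\big(|F|^{p-2}F\big) & \text{in } \Om_T=\Om\times(0,T),\\
u=0 & \text{on } \partial_{\rm par}\Om_T,
\end{cases}
\end{equation}
and for its stationary version
\begin{equation}\label{stationary}
\dv\big(\kappa(x)|Du|^{p-2}Du\big)=\dv\big(|F|^{p-2}F\big)\ \text{ in }\Om,\qquad u=0\ \text{ on }\partial\Om .
\end{equation}
Throughout, $\Om\subset\R^n$ is open and bounded, $n\ge2$, the map $u$ takes values in $\R^N$ with $N\geq1$, the coefficient $\kappa$ is measurable, and
$$
1<p<\infty,\qquad p\neq2,\qquad 0<\nu\le\kappa\le L .
$$
The choice $\nu=L=1$ gives the $p$-Laplacian, which is the case of main interest. We ask for which exponents $\gamma>p_0:=\max\{1,p-1\}$ one has the Calder\'on-Zygmund estimate
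\begin{equation}\label{CZ}
\|Du\|_{L^\gamma}\le c\,\|F\|_{L^\gamma}.
\end{equation}

\begin{rem}
For $\gamma<p$ the solutions have in general infinite energy. We work with {\it very weak} solutions, that is, with all distributional solutions in a given Sobolev class (see Section~\ref{sec_solutions}). They are not assumed to be limits of energy solutions.
\end{rem}

For $\gamma=p$, \eqref{CZ} is the energy estimate. For $\gamma>p$ and constant $\kappa$ it goes back to Iwaniec~\cite{Iwa83} and to DiBenedetto and Manfredi~\cite{DM93}. Its local parabolic version, for $p>2n/(n+2)$, is due to Acerbi and Mingione~\cite{AM07}. When $\kappa$ is only measurable, arguments of Gehring type give higher integrability up to an unspecified exponent $p+\eps$; see \cite{ME75,KL00} and, at the boundary, \cite{KK94,Par09}.

Much less is known below the natural exponent $p$. If the right-hand side is a function or a measure, there is a theory for solutions obtained by approximation~\cite{BG89,Min10}. In that setting Baroni, Di Castro and Palatucci~\cite{BDP13} proved global Lorentz estimates for parabolic equations with linear growth. They used a decay estimate for the level sets of the gradient, whose rate is given by the Gehring exponent. They also asked to what extent such results hold for other notions of solution, and observed that the evolutionary $p$-Laplacian calls for a different, intrinsic, approach. Their paper is our starting point. We pursue both questions for data in divergence form, for which the truncation arguments of~\cite{BG89} are not available.

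For such data the problem is an old one, already in the stationary case. Iwaniec~\cite{Iwa83} conjectured that for the $p$-Laplacian \eqref{CZ} holds for every $\gamma>p_0$. Iwaniec and Sbordone~\cite{IS94} conjectured that very weak $p$-harmonic functions of class $W^{1,\gamma}_{\rm loc}$, with $\gamma>p_0$, belong to $W^{1,p}_{\rm loc}$. Both statements are true for $\gamma>p-\eps$ with a small $\eps>0$; see~\cite{Iwa92,IS94,Lew93}. For the same range we refer to~\cite{KL02} for parabolic systems, to~\cite{AP15} for global Lorentz estimates, and to~\cite{BS16} for existence. On the other hand, both statements are false for $\gamma$ close to~$p_0$. This was discovered by Colombo and Tione~\cite{CT22} for the second conjecture (see also~\cite{KMSX24}), and then shown by Schikorra~\cite{Sch24} for the first. As far as we know, the exponent at which the transition occurs was not known for any $p\neq2$, not even in the plane.

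\vspace{1.5mm}

We find this exponent, together with the optimal exponent of higher integrability. Set
\begin{equation}\label{defK}
\KK(r):=\Big(\frac{r}{|p-r|}\Big)^{p}\Big(\frac{r-p+1}{r-1}\Big)^{p-2}\quad\text{for } r>p_0,\qquad \KK(p):=\infty .
\end{equation}
This function increases from $0$ to $\infty$ on $(p_0,p)$ and decreases from $\infty$ to $1$ on $(p,\infty)$. Hence the formula
\begin{equation}\label{defr}
(r_-,r_+):=\{r>p_0:\ \KK(r)>L/\nu\}
\end{equation}
defines two exponents $p_0<r_-<p<r_+\le\infty$, which depend only on $p$ and $L/\nu$.

\begin{thm}\label{thm_main}
Let $\Om$ be convex, let $r_-<\gamma<r_+$ and $F\in L^\gamma(\Om_T)$. Then every very weak solution $u\in L^{r_-}(0,T;W^{1,r_-}_0(\Om))$ to~\eqref{problem} satisfies
$$
\|Du\|_{L^\gamma(\Om_T)}\le c\,\|F\|_{L^\gamma(\Om_T)},
$$
where $c$ depends only on $p,\gamma,\nu,L$. If $\gamma\neq p$, then $L^\gamma$ can be replaced by any Lorentz space $L(\gamma,q)$ with $0<q\le\infty$, and $c$ depends also on $q$. The same holds for~\eqref{stationary}.
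\end{thm}

The problems are solvable in the same range.

\begin{thm}\label{thm_exist}
Let $\Om$ be convex and $r_-<\gamma<r_+$. For every $F\in L^\gamma(\Om_T)$, problem~\eqref{problem} has a very weak solution $u\in L^\gamma(0,T;W^{1,\gamma}_0(\Om))$. The same holds for~\eqref{stationary}.
\end{thm}

No other exponent is admissible in~\eqref{CZ}.

\begin{thm}\label{thm_sharp}
Let $\gamma\in(p_0,\infty)\setminus(r_-,r_+)$. For every $\Om$ there is a coefficient $\kappa=\kappa(x)$ with values in $[\nu,L]$ for which \eqref{CZ} fails, whatever the constant $c$. It fails both for~\eqref{problem} and for~\eqref{stationary}, already among smooth solutions with bounded data.
\end{thm}

The last result concerns local solutions, and includes the borderline exponent.

\begin{thm}\label{thm_vw}
Let $U\subset\R^n$ be open. Every distributional solution $u\in W^{1,r_-}_{\rm loc}(U)$ to
\begin{equation}\label{homog}
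\dv\big(\kappa(x)|Du|^{p-2}Du\big)=0\quad\text{in } U
\end{equation}
belongs to $W^{1,\gamma}_{\rm loc}(U)$ for all $\gamma<r_+$, and in particular is a weak solution. Conversely, if $p_0<\gamma<r_-$, then for a suitable $\kappa$ with values in $[\nu,L]$ there is a compactly supported distributional solution $u\in W^{1,\gamma}(U)\setminus W^{1,p}(U)$.
\end{thm}

\begin{rem}
For the $p$-Laplacian, $r_+=\infty$ and $r_-$ is the only root in $(p_0,p)$ of
$$
\Big(\frac{r-1}{r-p+1}\Big)^{p-2}=\Big(\frac{r}{p-r}\Big)^{p}.
$$
Thus, in every dimension, {\it the estimate conjectured by Iwaniec holds exactly for $\gamma>r_-$, and the regularity conjectured by Iwaniec and Sbordone holds exactly for $\gamma\ge r_-$}. The estimate is also valid in $\R^n$; see Remark~\ref{rem_Rn}. One finds $r_-\approx2.09$ for $p=3$ and $r_-=2+2/\sqrt3$ for $p=4$, while $p-r_-\to1/2$ as $p\to\infty$.

The linear case $p=2$ is not treated here. Formally, \eqref{defr} then gives $r_\pm=2\sqrt{L}/(\sqrt L\mp\sqrt\nu)$. These are the critical exponents of planar linear elliptic equations, which come from Astala's area distortion theorem~\cite{Ast94,LN97,Far03,AFS08}.
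\end{rem}

The proof of Theorem~\ref{thm_main} uses neither maximal operators, nor coverings, nor any regularity theory for the $p$-Laplacian. We write the equation as $u_t=\dv B$ and regard the pair $(Du,B)$ as the unknown. Given a level $\lambda$, we modify this pair on a set of small measure, keeping the relation $u_t=\dv B$, so as to achieve a bound
\begin{equation}\label{slab}
\Big|\frac{\alpha Du}{\lambda}-\frac{\beta B}{\lambda^{p-1}}\Big|\le\alpha+\beta .
\end{equation}
The modification comes from a vectorial obstacle problem for a linear heat operator. Its diffusivity is a multiple of $\lambda^{p-2}$, and this is how the intrinsic geometry enters. Since $p\neq2$, the slab~\eqref{slab} rotates as $\lambda$ varies, and treating the levels independently of each other loses the sharp exponents. We therefore lower $\lambda$ in small steps, modifying each time the {\it previous} modification. The cost of the rotation is controlled by the energy inequality, with no loss in the limit. The outcome is a majorant $\Lambda$ of $|Du|$ whose level sets obey a monotonicity formula (Theorem~\ref{thm_majorant}). For $r_-<r<p$ it gives
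$$
\lambda^{r-p}\int_{\{\Lambda\le\lambda\}}|Du|^p+\int_{\{\Lambda>\lambda\}}\Lambda^r\ \lesssim\ \int\min\big\{|F|^r,\lambda^{r-p}|F|^p\big\},
$$
and the exponents above $p$ are reached by reversing time.

\begin{rem}
Several ideas are borrowed. Our modification takes the place of the Lipschitz truncation of Lewis and of Kinnunen and Lewis~\cite{Lew93,KL02}. Obstacle problems were used as a substitute for the Calder\'on-Zygmund decomposition by Ouyang, Spector and Stockdale~\cite{OSS26} for the Riesz transform, and by De Filippis, Kuusi and Mingione~\cite{DKM26} for second order estimates for the $p$-Laplacian. The underlying $L^1$ estimate goes back to Brezis and Strauss~\cite{BS73}. The function $\NN$ in~\eqref{defN} is modelled on the integral representation of Burkholder's function~\cite{Bur84} found by Baernstein and Montgomery-Smith~\cite{BMS99}. Finally, the counterexamples are the staircase laminates of~\cite{Far03,AFS08,CT22,KMSX24,Sch24} with optimized parameters. We claim no novelty for that construction, and include it because its exact exponents are needed.
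\end{rem}

\begin{rem}
Theorem~\ref{thm_main} does not contain the results of~\cite{BDP13}, which allow rough domains and general vector fields. Some restriction on $\Om$ is unavoidable here, since re-entrant corners destroy \eqref{CZ} for large $\gamma$. We do not prove uniqueness in Theorem~\ref{thm_exist} for $\gamma<p$, nor a local parabolic version of Theorem~\ref{thm_vw}.
\end{rem}

Section~\ref{sec_preliminaries} contains the definitions and four auxiliary lemmas. In Section~\ref{sec_comparison} we construct the comparison maps and the majorant. The four theorems above are proved in Section~\ref{sec_proofs}.

\section{Preliminaries}\label{sec_preliminaries}

The letter $c$ stands for positive constants that can change at each occurrence. We write $\M:=\R^{N\times n}$, with the Euclidean norm and scalar product, and the divergence acts on rows. Target spaces are omitted from the notation. We set
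$$
a(\xi):=|\xi|^{p-2}\xi,\qquad Q:=\Om_T,\qquad z=(x,t).
$$
The proofs are written for~\eqref{problem}. For~\eqref{stationary} one takes $Q:=\Om$ and deletes all time derivatives and all initial and final values. The few other changes are indicated where they occur. For Young measures and laminates we refer to~\cite{Mul99}.

\subsection{Very weak solutions}\label{sec_solutions}

Let $s>p_0$. We call $(u,B)$ an {\it $s$-pair} if
$$
u\in L^s(0,T;W^{1,s}_0(\Om)),\qquad B\in L^{s/(p-1)}(Q),
$$
and if, after extending both maps by zero for $t<0$, we have $u_t=\dv B$ in the sense of distributions in $\Om\times(-\infty,T)$. A map $u$ is a {\it very weak solution} to~\eqref{problem} if $(u,B)$ is an $s$-pair for some $s>p_0$, where
\begin{equation}\label{defB}
B=\kappa\,a(Du)-a(F).
\end{equation}
Conversely, every $s$-pair solves~\eqref{problem} with the datum $F\in L^s(Q)$ defined by~\eqref{defB}. This $F$ depends continuously on $(Du,B)\in L^s\times L^{s/(p-1)}$. We call a pair {\it smooth} if $\partial\Om$ is smooth, $u,B\in C^\infty(\overline Q)$, and $u$ vanishes near $\partial_{\rm par}\Om_T$.

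\begin{lemma}\label{lem_approx}
Let $\Om$ be convex and let $(u,B)$ be an $s$-pair. There are smooth convex domains $\Om_j\Subset\Om$ and smooth pairs $(u_j,B_j)$ on $\Om_j\times(0,T)$ such that, after extension by zero, $Du_j\to Du$ in $L^s(Q)$ and $B_j\to B$ in $L^{s/(p-1)}(Q)$.
\end{lemma}

\begin{proof}
Put $m=s/(p-1)>1$ and $\varrho(x)={\rm dist}(x,\partial\Om)$. Take $\eta_j\in C_c^\infty(\Om)$ with $0\le\eta_j\le1$, $\eta_j=1$ on $\{\varrho>1/j\}$ and $|D\eta_j|\le c/\varrho$. Hardy's inequality in $W^{1,s}_0$ gives $D(\eta_ju)\to Du$ in $L^s$. Hardy's inequality in $W^{1,m'}_0$ gives $BD\eta_j\to0$ in the dual of $L^{m'}(0,T;W^{1,m'}_0(\Om))$. Thus $BD\eta_j=\dv Z_j$ with $Z_j\to0$ in $L^m(Q)$, and $(\eta_ju,\eta_jB-Z_j)$ is an $s$-pair. Choose a smooth convex $\Om_j\Subset\Om$ containing the support of $\eta_j$. It remains to mollify the last pair with a kernel supported in $\{|x|<\eps_j,\ \eps_j<t<2\eps_j\}$, for $\eps_j$ small enough, and to restrict it to $\Om_j$.
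\end{proof}

\begin{rem}\label{rem_norm}
For $\vartheta>0$, the map $u(x,\vartheta t)$ solves~\eqref{problem} on $(0,T/\vartheta)$ with coefficient $\vartheta\kappa(x,\vartheta t)$ and datum $\vartheta^{1/(p-1)}F(x,\vartheta t)$. So we may replace $[\nu,L]$ by any interval with the same ratio $L/\nu$.
\end{rem}

\subsection{Lorentz spaces}

For $1<\gamma<\infty$ and $0<q\le\infty$, the quasinorm of $g$ in $L(\gamma,q)$ is the quasinorm of $\lambda|\{|g|>\lambda\}|^{1/\gamma}$ in $L^q((0,\infty),{\rm d}\lambda/\lambda)$. In particular $L(\gamma,\gamma)=L^\gamma$. For $1<s<r$ we set
$$
\Phi_{s,r}(\tau):=\min\{\tau^s,\tau^r\},\qquad\tau\ge0 .
$$

\begin{lemma}\label{lem_lorentz}
Assume that $|\{|g|>\lambda\}|\le c_1\int_Q\Phi_{s,r}(|F|/\lambda)\dz$ for all $\lambda>0$. Then $\|g\|_{L(\gamma,q)}\le c\|F\|_{L(\gamma,q)}$ for $s<\gamma<r$ and $0<q\le\infty$, with $c=c(c_1,s,r,\gamma,q)$.
\end{lemma}

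\begin{proof}
For $k\in\mathbb Z$ let $g_k=2^{k\gamma}|\{|g|>2^k\}|$ and $f_k=2^{k\gamma}|\{|F|>2^k\}|$. The assumption gives $g_k\le c\sum_i2^{-\theta|k-i|}f_i$, with $\theta=\min\{\gamma-s,r-\gamma\}$. This convolution is bounded on $\ell^{q/\gamma}(\mathbb Z)$.
\end{proof}

\subsection{The critical exponents}

For $r>p_0$ we set
\begin{equation}\label{defab}
\alpha:=\frac1{r-1},\qquad\beta:=\frac1{r-p+1},\qquad R:=\alpha+\beta>\frac1r ,
\end{equation}
and, if $r\neq p$,
$$
\kappa_-(r):=\frac{(r-p+1)|p-r|}{r(r-1)},\qquad
\kappa_+(r):=\Big(\frac{r(r-p+1)}{(r-1)|p-r|}\Big)^{p-1}.
$$
Then $\KK=\kappa_+/\kappa_-$, and
\begin{align*}
(\log\kappa_-)'&=\frac{p}{r(r-p)}+\frac{p-2}{(r-1)(r-p+1)},\\
\frac{(\log\kappa_+)'}{p-1}&=-\frac{p}{r(r-p)}+\frac{p-2}{(r-1)(r-p+1)} .
\end{align*}
For $r<p$ this gives $(\log\KK)'=\frac{p^2}{r(p-r)}+\frac{(p-2)^2}{(r-1)(r-p+1)}>0$. For $r>p$ we have $(r-1)(r-p+1)>r(r-p)$, so that $\kappa_-$ increases to $1$ and $\kappa_+$ decreases to $1$. The properties of $\KK$ stated after~\eqref{defK} follow.

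The numbers $\kappa_\pm$ describe the sign of the function
\begin{equation}\label{defN}
\NN(E,B):=|\alpha E-\beta B|-\frac1r+\frac{E\cdot B}{r-p},\qquad E,B\in\M .
\end{equation}

\begin{lemma}\label{lem_alg}
Let $\kappa\in[\nu,L]$, let $E,F\in\M$ satisfy $|E|+|F|\le c_1$, and put $B=\kappa a(E)-a(F)$.
\begin{itemize}
\item[(i)] If $p_0<r<p$ and $[\nu,L]\subset[\kappa_-(r),\kappa_+(r)]$, then
$$
\NN(E,B)\le-\delta+c|F|^{p-1}
$$
with $\delta\ge0$. If $[\nu,L]\subset(\kappa_-(r),\kappa_+(r))$, one can take $\delta>0$.
\item[(ii)] If $p<r\le r_1$, $[\nu,L]\subset(\kappa_-(r_1),\kappa_+(r_1))$ and $|\alpha E+\beta B|\le R$, then
$$
\NN(E,-B)\le-\delta+c|F|^{r},
$$
with $\delta>0$ independent of $r\in(p,r_1]$.
\end{itemize}
The constants depend at most on $p,r,r_1,\nu,L,c_1$.
\end{lemma}

\begin{proof}
For real $X,Y$ and $\mu>0$ consider
$$
g(\mu):=\alpha\mu^{r-1}X-\beta\mu^{r-p+1}Y-\frac{\mu^r}r+\frac{\mu^{r-p}XY}{r-p}.
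$$
Then
$$
g'(\mu)=\mu^{r-p-1}(X-\mu)(Y+\mu^{p-1}).
$$
Let $\varsigma={\rm sign}(p-r)$, $\tau>0$ and $\tau_\kappa=\kappa^{1/(p-1)}\tau$. Substitution gives
\begin{equation}\label{val1}
g(\tau)=\frac{\tau^r}{r(r-1)}\Big[1-\frac{\kappa}{\kappa_-}\Big]\qquad\text{if }(X,Y)=(\tau,\varsigma\kappa\tau^{p-1}),
\end{equation}
\begin{equation}\label{val2}
g(\tau_\kappa)=\frac{(p-1)\tau_\kappa^r}{r(r-p+1)}\Big[1-\Big(\frac{\kappa_+}{\kappa}\Big)^{\frac1{p-1}}\Big]\quad\text{if }(X,Y)=(-\varsigma\tau,-\kappa\tau^{p-1}).
\end{equation}

(i) Assume first that $F=0$. We have $\NN(0,0)=-1/r$. If $\tau=|E|>0$, then $\NN(E,B)$ equals $g(1)$ for one of the two choices $(X,Y)=\pm(\tau,\kappa\tau^{p-1})$. The maximum of $g$ is attained at $\tau$ for the first choice, and at $\tau_\kappa$ for the second. By \eqref{val1}--\eqref{val2}, $\NN(E,B)\le0$, with strict inequality if $\kappa_-<\kappa<\kappa_+$. The claim follows by compactness and the Lipschitz continuity of $\NN$ in $B$.

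(ii) By monotonicity, $\kappa_-(r)<\kappa<\kappa_+(r)$. Let $F=0$ and $\tau=|E|>0$. Then $\NN(E,-B)=g(1)$ with $(X,Y)=(\tau,-\kappa\tau^{p-1})$, and the constraint $|\alpha E+\beta B|\le R$ implies $\min\{\tau,\tau_\kappa\}\le1$. The function $g$ increases between $\tau$ and $\tau_\kappa$ and decreases afterwards. Therefore $g(1)\le g(\max\{\tau,\tau_\kappa\})<0$, by \eqref{val1}--\eqref{val2}.

To obtain a uniform $\delta$, consider
$$
\tilde\NN:=|\alpha E+\beta B|-\frac1r-\frac{\kappa|E|^p}{r-p}
$$
on the compact set of all $(r,\kappa,E,F)$ allowed in the statement, with $r=p$ included. For $r=p$ the last fraction is read as $\infty$ if $E\neq0$ and as $0$ if $E=0$. Then $\tilde\NN$ is upper semicontinuous, and negative where $F=0$. Hence $\tilde\NN\le-2\delta+c|F|^{p-1}$, with $\delta>0$ independent of $r$. Finally $\NN(E,-B)\le\tilde\NN+c_1|F|^{p-1}/(r-p)$, and we conclude by Young's inequality.

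Only the span of $E$ and $F$ is involved, so the constants do not depend on $n$ and $N$.
\end{proof}

\subsection{The vector Laplacian in convex domains}

Let $\Om$ be smooth and convex, and let $\mathcal H\ge0$ be the sum of the principal curvatures of $\partial\Om$. Let $V$ be the space of those $\psi\in W^{1,2}(\Om;\M)$ whose rows are normal to $\partial\Om$ in the sense of traces. On $V$ we consider the closed symmetric form
$$
\mathcal E(\psi,\varphi):=\int_\Om D\psi\cdot D\varphi\dx+\int_{\partial\Om}\mathcal H\,\psi\cdot\varphi\dd S,
$$
and we call $\LL$ the associated self-adjoint operator in $L^2(\Om;\M)$. We need the following classical identity~\cite[Theorem 3.1.1.1]{Gri85}, valid for every $w\in W^{1,2}(\Om;\R^n)$ that is normal to $\partial\Om$:
\begin{equation}\label{gaffney}
\int_\Om(\dv w)^2\dx=\int_\Om\sum_{i,j}D_iw_j\,D_jw_i\dx+\int_{\partial\Om}\mathcal H|w|^2\dd S .
\end{equation}

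\begin{lemma}\label{lem_hodge}
Let $\psi$ be in the domain of $\LL$. Then $\psi\in W^{2,2}_{\rm loc}(\Om)$, $\LL\psi=-\Delta\psi$, and $\dv\psi\in W^{1,2}_0(\Om)$ with $\|D\dv\psi\|_{L^2}\le\|\LL\psi\|_{L^2}$. Moreover, for every $\eps>0$,
\begin{equation}\label{kato}
\int_\Om\LL\psi\cdot\frac{\psi}{\sqrt{\eps^2+|\psi|^2}}\dx\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Test functions with compact support give $\LL\psi=-\Delta\psi$, and hence the interior regularity. If $\zeta\in W^{2,2}\cap W^{1,2}_0(\Om;\R^N)$, then $D\zeta\in V$. Polarizing~\eqref{gaffney} and using the symmetry of $D^2\zeta$, we get
$$
\int_\Om\dv\psi\cdot\Delta\zeta\dx=\mathcal E(\psi,D\zeta)=\int_\Om\LL\psi\cdot D\zeta\dx .
$$
The solution $w\in W^{1,2}_0(\Om)$ of $-\Delta w=\dv\LL\psi$ satisfies the same identity in place of $\dv\psi$. Since $\Delta\zeta$ ranges over all of $L^2$, we have $\dv\psi=w$, and the bound follows.

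Finally, $\varphi=\psi/\sqrt{\eps^2+|\psi|^2}$ belongs to $V$. We have $\psi\cdot\varphi\ge0$, and $D\psi\cdot D\varphi\ge0$ by the convexity of $\xi\mapsto\sqrt{\eps^2+|\xi|^2}$. Since $\mathcal H\ge0$, this gives~\eqref{kato}.
\end{proof}

\section{Comparison results and a majorant for the gradient}\label{sec_comparison}

In this section $\Om$ is smooth and convex, and the nonlinear relation~\eqref{defB} plays no role. We call $(u,B)$ an {\it energy pair} if $u\in L^2(0,T;W^{1,2}_0(\Om))$, $B\in L^2(Q)$ and $u_t=\dv B$ in $Q$. Then $u\in C([0,T];L^2(\Om))$, and we allow $u(0)\neq0$. Testing with $u$ gives
\begin{equation}\label{energy}
\int_QDu\cdot B\dz=J-\tfrac12\|u(T)\|_{L^2}^2\le J,\qquad\text{where } J:=\tfrac12\|u(0)\|_{L^2}^2 .
\end{equation}
In the stationary case the integral vanishes and $J:=0$.

We begin with the comparison at a single level.

\begin{lemma}\label{lem_comp}
Let $(u,B)$ be an energy pair and let $\alpha_0,\beta_0,R_0>0$. There are an energy pair $(v,H)$ with $v(0)=u(0)$ and a measurable set $O\subset Q$ such that
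\begin{gather}
(Dv,H)=(Du,B)\quad\text{a.e. in }Q\setminus O,\label{comp1}\\
|\alpha_0Dv-\beta_0H|\le R_0\quad\text{a.e. in }Q,\label{comp2}\\
R_0|O|\le\int_O|\alpha_0Du-\beta_0B|\dz .\label{comp3}
\end{gather}
\end{lemma}

\begin{proof}
Put $f=\alpha_0Du-\beta_0B\in L^2(Q)$. Consider on $L^2(\Om;\M)$ the convex and lower semicontinuous functional equal to $\frac12\mathcal E(\psi,\psi)+R_0\int_\Om|\psi|\dx$ on $V$, and to $\infty$ elsewhere. Its second term is continuous, so its subdifferential is the sum of those of the two terms. By the existence theorem for gradient flows with $L^2$ forcing~\cite[Th\'eor\`eme 3.6]{Bre73}, there are $\psi\in W^{1,2}(0,T;L^2(\Om;\M))$, with $\psi(0)=0$ and $\LL\psi\in L^2(Q)$, and $\xi\in L^\infty(Q;\M)$ such that
\begin{equation}\label{obstacle}
\frac{\beta_0}{\alpha_0}\psi_t+\LL\psi+\xi=f,\qquad|\xi|\le R_0,\qquad\xi=R_0\frac{\psi}{|\psi|}\ \text{ in } O:=\{\psi\neq0\}.
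\end{equation}
In the stationary case, $\psi$ is the minimizer of the functional minus $\int_\Om f\cdot\psi\dx$. Define
$$
v:=u+\frac1{\alpha_0}\dv\psi,\qquad H:=B+\frac1{\alpha_0}\psi_t+\frac1{\beta_0}\big(D\dv\psi-\Delta\psi\big).
$$
The last bracket is divergence free, so that $v_t=\dv H$. By Lemma~\ref{lem_hodge}, $(v,H)$ is an energy pair, and $v(0)=u(0)$. Moreover
$$
\alpha_0Dv-\beta_0H=f-\frac{\beta_0}{\alpha_0}\psi_t+\Delta\psi=\xi,
$$
which is~\eqref{comp2}. By the locality of weak derivatives, $\psi_t$ and $D^2\psi$ vanish a.e.\ in $\{\psi=0\}$, which is~\eqref{comp1}.

Now multiply~\eqref{obstacle} by $\psi/\sqrt{\eps^2+|\psi|^2}$ and integrate over $Q$. The first term gives a positive multiple of $\int_\Om(\sqrt{\eps^2+|\psi(T)|^2}-\eps)\dx\ge0$. The second one is nonnegative by~\eqref{kato}. Letting $\eps\to0$ we obtain $\int_O(f-\xi)\cdot\psi/|\psi|\dz\ge0$, and~\eqref{comp3} follows.
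\end{proof}

We now iterate this lemma. With the notation~\eqref{defab}, put
$$
\rho_\lambda(E,B):=\Big|\frac{\alpha E}{\lambda}-\frac{\beta B}{\lambda^{p-1}}\Big|,\qquad\lambda>0 .
$$
The majorant will be the level at which a point is modified for the first time. It is obtained as a weak limit, and for this reason it is defined on an extension of $Q$.

\begin{thm}\label{thm_majorant}
Let $r>p_0$, $r\neq p$, and let $(u,B)$ be an energy pair with $Du$ and $B$ bounded. There are $M>0$ and a measure $\pi$ on $Q\times[0,M]$, whose projection on $Q$ is the Lebesgue measure, with the following properties. Here $\Lambda$ denotes the last coordinate.
\begin{itemize}
\item[(i)] $\pi$-almost everywhere we have
$$
|Du|+|B|^{\frac1{p-1}}\le c_0\Lambda,\qquad\text{and}\qquad\rho_\Lambda(Du,B)\le R\ \text{ if }\Lambda>0 .
$$
The constant $c_0=c_0(p,r)$ is bounded for $r$ in compact subsets of $(p_0,\infty)$.
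\item[(ii)] Let $\mu(\lambda):=\pi(\{\Lambda>\lambda\})$, $G(\lambda):=J-\int_{\{\Lambda\le\lambda\}}Du\cdot B\dpi$, and
$$
W(\lambda):=\Big(R-\frac1r\Big)\lambda^r\mu(\lambda)+\frac{\lambda^{r-p}}{r-p}\,G(\lambda).
$$
Then, whenever $0<\lambda'<\lambda''$,
\begin{equation}\label{mono}
W(\lambda')-W(\lambda'')\le\int_{\{\lambda'<\Lambda\le\lambda''\}}\Lambda^r\,\NN\Big(\frac{Du}{\Lambda},\frac{B}{\Lambda^{p-1}}\Big)\dpi .
\end{equation}
\end{itemize}
\end{thm}

\begin{proof}
\step{Step 1 - The iteration.} Write $P=(Du,B)$, and choose $M$ such that $\rho_\lambda(P)\le R$ a.e.\ for all $\lambda\ge M$. Fix $h>0$ and let $\lambda_k=e^{kh}$, $k\in\mathbb Z$.

We define energy pairs $(u_k,B_k)$ and sets $O_k$ by downward induction, and write $P_k=(Du_k,B_k)$. If $\lambda_k\ge M$, we take $(u_k,B_k)=(u,B)$ and $O_k=\emptyset$. Otherwise, $(u_k,B_k)$ and $O_k$ are given by Lemma~\ref{lem_comp}, applied to $(u_{k+1},B_{k+1})$ with $\alpha_0=\alpha/\lambda_k$, $\beta_0=\beta/\lambda_k^{p-1}$ and $R_0=R$. Let $A_k=\bigcup_{i\ge k}O_i$. All the maps $u_k$ have the same initial value. Hence, for every $k$,
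\begin{equation}\label{it1}
P_k=P\ \text{ in }Q\setminus A_k,\qquad\rho_{\lambda_k}(P_k)\le R\ \text{ in }Q,\qquad\int_QDu_k\cdot B_k\dz\le J,
\end{equation}
and
\begin{equation}\label{it2}
\int_{O_k}\big(\rho_{\lambda_k}(P_{k+1})-R\big)\dz\ge0 .
\end{equation}

\step{Step 2 - The cost of one step.} Put
$$
X=\frac{\alpha Du_{k+1}}{\lambda_{k+1}},\qquad Y=\frac{\beta B_{k+1}}{\lambda_{k+1}^{p-1}},\qquad\sigma=e^h,\qquad\tau=e^{(p-1)h}.
$$
By~\eqref{it1} we have $|X-Y|\le R$, and therefore $|X+Y|^2\le R^2+4X\cdot Y$. Since $\rho_{\lambda_k}(P_{k+1})=|\sigma X-\tau Y|$, the triangle inequality and Young's inequality give
\begin{align}
\rho_{\lambda_k}(P_{k+1})-R
&\le R\Big(\frac{\sigma+\tau}2-1\Big)+\frac{|\sigma-\tau|}2\,|X+Y|\notag\\
&\le R\Big(\frac{\sigma+\tau}2-1\Big)+\frac{\alpha\beta(\sigma-\tau)^2}{4h}+\frac{h}{4\alpha\beta}\big(R^2+4X\cdot Y\big)\notag\\
&=h\big(b_h+\lambda_{k+1}^{-p}\,Du_{k+1}\cdot B_{k+1}\big).\label{cost}
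\end{align}
The last equality defines the number $b_h$. From $\alpha\beta(p-2)=\beta-\alpha$ and $R/(\alpha\beta)=2r-p$ we get
\begin{equation}\label{bh}
\lim_{h\to0}b_h=\frac{Rp}2+\frac{(\beta-\alpha)^2+R^2}{4\alpha\beta}=\frac{Rp}2+\frac{R^2}{2\alpha\beta}-1=Rr-1 .
\end{equation}

The right-hand side of the first line of~\eqref{cost} is nonnegative, and hence so is the last line. We split $O_k$ in~\eqref{it2} into two parts. On $O_k\setminus A_{k+1}=A_k\setminus A_{k+1}$ we have $P_{k+1}=P$. On $O_k\cap A_{k+1}$ we use~\eqref{cost}, and then enlarge the domain of integration to $A_{k+1}$. By~\eqref{it1},
$$
\int_{A_{k+1}}Du_{k+1}\cdot B_{k+1}\dz\le J-\int_{Q\setminus A_{k+1}}Du\cdot B\dz .
$$
Define $\Lambda_h:=\lambda_k$ on $A_k\setminus A_{k+1}$, and $\Lambda_h:=0$ outside $\bigcup_kA_k$. Then $0\le\Lambda_h\le M$, and we have proved that
\begin{multline}\label{discrete}
\int_{\{\Lambda_h=\lambda_k\}}\big(R-\rho_{\lambda_k}(P)\big)\dz\\
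\le h\,b_h\,|\{\Lambda_h>\lambda_k\}|+h\,\lambda_{k+1}^{-p}\Big(J-\int_{\{\Lambda_h\le\lambda_k\}}Du\cdot B\dz\Big).
\end{multline}
The comparison pairs no longer appear in this inequality.

\step{Step 3 - Passage to the limit.} Along a sequence $h\to0$, the functions $\Lambda_h$ generate a Young measure $\pi$. That is, $\int_Q\Psi(z,\Lambda_h(z))\dz\to\int\Psi\dpi$ for every bounded Carath\'eodory function $\Psi$ on $Q\times[0,M]$.

By~\eqref{it1}, $\rho_{\lambda_k}(P)\le R$ where $\Lambda_h<\lambda_k$. It follows that $\int(\rho_\lambda(P)-R)_+(\lambda-\Lambda)_+\dpi=0$ for each $\lambda>0$. Thus, $\pi$-a.e., $\rho_\lambda(P)\le R$ for all $\lambda>\Lambda$. Combining this bound at $\lambda$ and at $2\lambda$, we get
$$
|1-2^{2-p}|\,\beta|B|\le3R\lambda^{p-1},\qquad\alpha|Du|\le R\lambda+\beta|B|\lambda^{2-p}.
$$Since $p\neq2$, (i) follows on letting $\lambda\downarrow\Lambda$.

Next, take $0\le\phi\in C_c(0,\infty)$, multiply~\eqref{discrete} by $\phi(\lambda_k)$ and sum over $k$. As $h\to0$, uniformly in $\ell\in[0,M]$,
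$$
\sum_{\lambda_k<\ell}h\,\phi(\lambda_k)\to\int_0^\ell\phi\,\frac{{\rm d}\lambda}{\lambda},\qquad
\sum_{\lambda_k\ge\ell}h\,\phi(\lambda_k)\lambda_{k+1}^{-p}\to\int_\ell^\infty\phi\,\lambda^{-p}\,\frac{{\rm d}\lambda}{\lambda},
$$
and the limits are continuous in $\ell$. By~\eqref{bh} and Fubini's theorem we obtain
\begin{equation}\label{continuous}
\int\phi(\Lambda)\big(R-\rho_\Lambda(P)\big)\dpi\le\int_0^\infty\phi(\lambda)\big[(Rr-1)\mu(\lambda)+\lambda^{-p}G(\lambda)\big]\frac{{\rm d}\lambda}{\lambda}.
\end{equation}
This is an inequality between Radon measures on $(0,\infty)$, so it also holds for $\phi(\lambda)=\lambda^r\mathbf 1_{(\lambda',\lambda'']}(\lambda)$. On the other hand, the product rule gives
\begin{multline*}
W(\lambda'')-W(\lambda')=\int_{\lambda'}^{\lambda''}\lambda^r\big[(Rr-1)\mu(\lambda)+\lambda^{-p}G(\lambda)\big]\frac{{\rm d}\lambda}{\lambda}\\
-\int_{\{\lambda'<\Lambda\le\lambda''\}}\Big[\Big(R-\frac1r\Big)\Lambda^r+\frac{\Lambda^{r-p}}{r-p}\,Du\cdot B\Big]\dpi .
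\end{multline*}
Bounding the first integral from below by~\eqref{continuous} and recalling~\eqref{defN}, we get~\eqref{mono}.
\end{proof}

\section{Proof of the main results}\label{sec_proofs}

\subsection{Integrability of $Du$}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
In the first two steps $(u,B)$ is a smooth pair and $F$ is defined by~\eqref{defB}. By Young's inequality,
\begin{equation}\label{coerc}
Du\cdot B\ge\frac\nu2|Du|^p-c|F|^p .
\end{equation}
Moreover, Theorem~\ref{thm_majorant}(i) and~\eqref{defB} give $|Du|+|F|\le c_1\Lambda$. So Lemma~\ref{lem_alg} can be applied to $Du/\Lambda$ and $F/\Lambda$ where $\Lambda>0$.

\step{Step 1 - Level set estimates below $p$.} Let $r_-\le r<p$. By~\eqref{defr} and Remark~\ref{rem_norm} we may assume that $[\nu,L]$ is contained in $[\kappa_-(r),\kappa_+(r)]$, and in its interior if $r>r_-$. We apply Theorem~\ref{thm_majorant} to $(u,B)$. Here $J=0$, and $W(\lambda'')\to0$ as $\lambda''\to\infty$. Hence, for all $\lambda>0$,
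\begin{equation}\label{low0}
\Big(R-\frac1r\Big)\lambda^r\mu(\lambda)+\frac{\lambda^{r-p}}{p-r}\int_{\{\Lambda\le\lambda\}}\!Du\cdot B\dpi
\le\int_{\{\Lambda>\lambda\}}\!\Lambda^r\NN\Big(\frac{Du}{\Lambda},\frac{B}{\Lambda^{p-1}}\Big)\dpi .
\end{equation}
We use~\eqref{coerc} on the left and Lemma~\ref{lem_alg}(i) on the right. For $0<\eps\le1$ we have
\begin{gather*}
\Lambda^{r-p+1}|F|^{p-1}\le\eps^{p-1}\Lambda^r+\eps^{-1}\Lambda^{r-p}|F|^p,\\
\max\{\Lambda,\lambda\}^{r-p}|F|^p\le c\,\lambda^r\Phi_{r,p}(|F|/\lambda).
\end{gather*}
Therefore
\begin{multline}\label{low1}
\lambda^r\mu(\lambda)+\lambda^{r-p}\int_{\{\Lambda\le\lambda\}}|Du|^p\dpi+\delta\int_{\{\Lambda>\lambda\}}\Lambda^r\dpi\\
\le c\,\eps^{p-1}\int_{\{\Lambda>\lambda\}}\Lambda^r\dpi+\frac{c\,\lambda^r}{\eps}\int_Q\Phi_{r,p}(|F|/\lambda)\dz .
\end{multline}
If $r>r_-$, then $\delta>0$, and for small $\eps$ the first term on the right can be absorbed. Since $|Du|\le c_1\Lambda$, we obtain
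\begin{equation}\label{low}
\int_Q\Phi_{r,p}(|Du|/\lambda)\dz\le c\int_Q\Phi_{r,p}(|F|/\lambda)\dz\qquad\text{for } r_-<r<p .
\end{equation}

If $r=r_-$, we need a bound for $\Lambda$. On bounded sets,
$$
\NN(E,B)\le-\frac1r+c(|E|+|B|)\le-\frac1{2r}+c\big(|E|^r+|B|^{\frac r{p-1}}\big).
$$
The left-hand side of~\eqref{low0} tends to zero with $\lambda$, because $|Du\cdot B|\le c\Lambda^p$. Thus $\int\Lambda^r\dpi\le c\int_Q(|Du|^r+|F|^r)\dz$, and for $r=r_-$ estimate~\eqref{low1} gives
\begin{multline}\label{endpoint}
\lambda^r|\{|Du|>c_1\lambda\}|\\
\le c\,\eps^{p-1}\int_Q\big(|Du|^r+|F|^r\big)\dz+\frac{c\,\lambda^r}{\eps}\int_Q\Phi_{r,p}(|F|/\lambda)\dz .
\end{multline}

\step{Step 2 - Level set estimates above $p$.} Fix $r_1\in(p,r_+)$ and let $p<r\le r_1$. We may assume that $[\nu,L]\subset(\kappa_-(r_1),\kappa_+(r_1))$. This time we apply Theorem~\ref{thm_majorant} to the reversed energy pair
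$$
\big(u(x,T-t),\,-B(x,T-t)\big),
$$
and we omit the reflection from the notation. The constant $c_1$ can be chosen independent of $r\in(p,r_1]$. By~\eqref{energy} for the original pair, $J=\frac12\|u(T)\|_{L^2}^2=-\int_QDu\cdot B\dz$. Hence, by~\eqref{coerc},
$$
G(\lambda)=-\int_{\{\Lambda>\lambda\}}Du\cdot B\dpi\le c\int_{\{\Lambda>\lambda\}}|F|^p\dpi .
$$
Since $r>p$, we have $W(\lambda')\to0$ as $\lambda'\to0$. So \eqref{mono} and Lemma~\ref{lem_alg}(ii) yield
\begin{align*}
\delta\int_{\{\Lambda\le\lambda\}}\Lambda^r\dpi
&\le R\lambda^r\mu(\lambda)+c\int_{\{\Lambda\le\lambda\}}|F|^r\dpi+c\,\lambda^{r-p}\int_{\{\Lambda>\lambda\}}|F|^p\dpi\\
&\le(R+1)\lambda^r\mu(\lambda)+c\,\lambda^r\int_Q\Phi_{p,r}(|F|/\lambda)\dz .
\end{align*}
In the second line we used $|F|\le c_1\Lambda$ and the elementary inequality $c\tau^p\le1+c'\Phi_{p,r}(\tau)$.

The function $I(\lambda):=\int\min\{\Lambda,\lambda\}^r\dpi$ is bounded and Lipschitz, and $\lambda I'(\lambda)=r\lambda^r\mu(\lambda)$ a.e. Since $R\le p/(p-1)$, there is $\theta>0$, independent of $r\in(p,r_1]$, such that
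$$
2\theta I(\lambda)\le\lambda I'(\lambda)+c\,\lambda^r\int_Q\Phi_{p,r}(|F|/\lambda)\dz\qquad\text{for a.e. }\lambda>0 .
$$
Integrating the derivative of $\lambda^{-2\theta}I(\lambda)$ up to infinity, we find
$$
I(\lambda)\le c\int_\lambda^\infty\Big(\frac\lambda\ell\Big)^{2\theta}\,\ell^r\int_Q\Phi_{p,r}(|F|/\ell)\dz\,\frac{{\rm d}\ell}{\ell}.
$$
If $p\le s<r\le s+\theta$ and $\ell\ge\lambda$, then $\ell^r\Phi_{p,r}(\tau/\ell)\le(\ell/\lambda)^\theta\lambda^r\Phi_{s,r}(\tau/\lambda)$ for all $\tau\ge0$. We conclude that, for $p\le s<r\le\min\{s+\theta,r_1\}$,
\begin{equation}\label{high}
\int_Q\min\{|Du|,\lambda\}^r\dz\le c\,\lambda^r\int_Q\Phi_{s,r}(|F|/\lambda)\dz .
\end{equation}

\step{Step 3 - Conclusion.} None of the constants above depends on $n,N,\Om$ or $T$. Since $\Phi_{s,r}(\tau)\le\tau^s$, Lemma~\ref{lem_approx} shows that, in any bounded convex domain, \eqref{low} and \eqref{endpoint} hold for all $r$-pairs and \eqref{high} holds for all $s$-pairs.

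Let $u$ be as in the statement, with $F\in L(\gamma,q)$. Then $F\in L^s$ for all $s<\gamma$. Note that $(u,B)$ is an $s$-pair as soon as $Du,F\in L^s$, because $\partial\Om$ is Lipschitz. Take $r_-<s<\min\{\gamma,p\}$. For $\lambda>1$ we use~\eqref{endpoint} with $\eps=\lambda^{(r_--s)/p}$, together with $\Phi_{r_-,p}(\tau)\le\tau^s$. This gives
$$
|\{|Du|>c_1\lambda\}|\le C\lambda^{-r_--(s-r_-)(p-1)/p},
$$
with $C$ depending on $u$ and $F$. Hence $(u,B)$ is an $r$-pair for some $r\in(r_-,s)$ depending only on $p$, $r_-$ and $s$, and \eqref{low} is available.

If $\gamma<p$, the theorem follows from~\eqref{low} and Lemma~\ref{lem_lorentz}. If $F\in L^p$, we multiply~\eqref{low} by $\lambda^p$ and let $\lambda\to\infty$, which gives $\|Du\|_{L^p}\le c\|F\|_{L^p}$.

Finally, let $\gamma>p$ and fix $r_1\in(\gamma,r_+)$. We already know that $Du\in L^p$. If $s$ and $r$ are as in~\eqref{high}, $Du\in L^s$ and $F\in L^r$, then letting $\lambda\to\infty$ there gives $Du\in L^r$. After finitely many steps we reach $Du\in L^s$ with $\max\{p,\gamma-\theta\}<s<\gamma$. Now \eqref{high} with $r=\min\{s+\theta,r_1\}>\gamma$ and Lemma~\ref{lem_lorentz} complete the proof.
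\end{proof}

\begin{rem}\label{rem_Rn}
Let $u$ solve the equation in~\eqref{stationary} in all of $\R^n$, with $Du,F\in L^\gamma(\R^n)$ and $r_-<\gamma<r_+$. Take $u_j\in C_c^\infty(\R^n)$ with $Du_j\to Du$ in $L^\gamma$, and apply Theorem~\ref{thm_main} to the pair $(u_j,B)$ in a ball containing the support of $u_j$. The constant does not depend on the ball, so \eqref{CZ} holds in $\R^n$.
\end{rem}

\subsection{Solvability}

As in~\cite{DHM97}, we identify the limit of the approximating problems by means of a div-curl inequality for a Young measure. The level set estimate~\eqref{low} provides the integrability needed for this.

\begin{proof}[Proof of Theorem~\ref{thm_exist}]
If $F\in L^p$, the theory of monotone operators gives an energy solution, and Theorem~\ref{thm_main} applies to it. So let $\gamma<p$. Fix $r\in(r_-,\gamma)$, and put $m=r/(p-1)$ and $\bar m=\gamma/(p-1)$.

Let $(u_k,B_k)$ be the pairs corresponding to the energy solutions with data $F\mathbf 1_{\{|F|\le k\}}$. By Theorem~\ref{thm_main}, along a subsequence they converge weakly to a $\gamma$-pair $(u,B)$, and $Du_k$ generates a Young measure $(\omega_z)_{z\in Q}$ with $\int_Q\int|\xi|^\gamma\dd\omega_z\dz<\infty$. It suffices to prove that $\omega_z$ is a Dirac mass for a.e.\ $z$, since then~\eqref{defB} passes to the limit. Put
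$$
E_z(\xi):=\xi-Du(z),\qquad H_z(\xi):=\kappa(z)\Big(a(\xi)-\int a\dd\omega_z\Big).
$$

\step{Step 1 - Localization.} Let $\Psi(z,E,H)$ be a Carath\'eodory function with $\Psi(z,0,0)=0$ and $|\Psi|\le c(1+|E|^r+|H|^m)$. Assume that $\int_Q\Psi(z,Dv,H)\dz\ge0$ for every $r$-pair $(v,H)$. We claim that
\begin{equation}\label{local}
\int\Psi(z,E_z,H_z)\dd\omega_z\ge0\qquad\text{for a.e. }z\in Q .
\end{equation}
Let $(v_k,H_k)=(u_k-u,B_k-B)$. By the Aubin-Lions lemma, $v_k\to0$ in $L^r(Q)$. For $\eta\in C_c^\infty(Q)$ we have
$$
(\eta v_k)_t=\dv(\eta H_k)+g_k,\qquad g_k:=\eta_tv_k-H_kD\eta,
$$
and $g_k\rightharpoonup0$ in $L^l(Q)$, where $l=\min\{\gamma,\bar m\}>1$. Let $Y_k(\cdot,t)$ be the gradient of the Newtonian potential of $g_k(\cdot,t)$, so that $\dv Y_k=g_k$. By the linear Calder\'on-Zygmund theory, $DY_k$ is bounded in $L^l$. Also, $Y_k$ is bounded in $L^{\bar m}$ on bounded sets, because $v_k=\dv\int_0^tH_k$. Denote mollification in $x$ by a superscript $\eps$. Then $\|Y_k-Y_k^\eps\|_{L^l(Q)}\le c\eps$, and by interpolation $Y_k-Y_k^\eps\to0$ in $L^m(Q)$ as $\eps\to0$, uniformly in $k$. For fixed $\eps$, the functions $\int_0^tDg_k^\eps$ are uniformly bounded and tend to zero pointwise. Therefore, if $\eps=\eps_k\to0$ slowly enough, the $r$-pairs
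$$
(\tilde v_k,\tilde H_k):=\Big(\eta v_k-\int_0^tg_k^{\eps},\ \ \eta H_k+Y_k-Y_k^{\eps}\Big)
$$
satisfy $(D\tilde v_k,\tilde H_k)-\eta\,(Dv_k,H_k)\to0$ in $L^r\times L^m$. In the stationary case one takes $(\eta v_k,\eta H_k+Y_k)$ and uses Rellich's theorem.

Since $r<\gamma$, the functions $\Psi(z,D\tilde v_k,\tilde H_k)$ are equi-integrable. In the limit we get $\int_Q\int\Psi(z,\eta E_z,\eta H_z)\dd\omega_z\dz\ge0$. Letting $\eta$ tend, boundedly and a.e., to the indicator function of an arbitrary measurable set, we obtain~\eqref{local}.

\step{Step 2 - The measure $\omega_z$ has finite $p$-th moment.} Write $\Phi=\Phi_{r,p}$. By~\eqref{low} and Step 1, for a.e.\ $z$ and all $\lambda\in\mathbb N$,
$$
\int\Phi(|E_z|/\lambda)\dd\omega_z\le c\int\Phi\big(|H_z-\kappa(z)a(E_z)|^{\frac1{p-1}}/\lambda\big)\dd\omega_z ,
$$
and both sides are finite. For every $\eps\in(0,1)$ there is $C=C(\eps,z)$ such that $|H_z-\kappa(z)a(E_z)|^{1/(p-1)}\le\max\{\eps|E_z|,C\}$. Since $\Phi(\eps\tau)\le\eps^r\Phi(\tau)$, for small $\eps$ we can absorb and get $\lambda^p\int\Phi(|E_z|/\lambda)\dd\omega_z\le c\,C^p$. Letting $\lambda\to\infty$, we find $\int|\xi|^p\dd\omega_z<\infty$.

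\step{Step 3 - The div-curl inequality.} For $\lambda\in\mathbb N$ set
$$
\Psi_\lambda(E,H):=\max\Big\{\Big|\frac E\lambda-\frac{H}{\lambda^{p-1}}\Big|-1,\ \min\Big\{-\frac{E\cdot H}{\lambda^p},\,1\Big\}\Big\}.
$$
Let $(v,H)$ be a smooth pair. Lemma~\ref{lem_comp}, with $\alpha_0=1/\lambda$, $\beta_0=\lambda^{1-p}$ and $R_0=2$, gives a pair $(v',H')$ and a set $O$. By~\eqref{comp2}, $-\lambda^{-p}Dv'\cdot H'\le1$ a.e. So \eqref{energy}, \eqref{comp1} and \eqref{comp3} yield
\begin{align*}
0\le-\lambda^{-p}\int_QDv'\cdot H'\dz&\le\int_{Q\setminus O}\min\{-\lambda^{-p}Dv\cdot H,1\}\dz+|O|\\
&\le\int_Q\Psi_\lambda(Dv,H)\dz .
\end{align*}
By Lemma~\ref{lem_approx}, the last integral is nonnegative for all $r$-pairs. Thus \eqref{local} holds for $\Psi_\lambda$.

Now $\lambda^p\Psi_\lambda(E,H)=-E\cdot H$ if $|E|\le\lambda/4$ and $|H|\le\lambda^{p-1}/4$, while $\lambda^p|\Psi_\lambda|\le c(|E|^p+|H|^{p/(p-1)})$ everywhere. By Step 2 and dominated convergence, $\int E_z\cdot H_z\dd\omega_z\le0$. As $E_z$ has mean zero, this reads
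$$
\int\big(\xi-Du(z)\big)\cdot\big(a(\xi)-a(Du(z))\big)\dd\omega_z(\xi)\le0 .
$$
The strict monotonicity of $a$ gives $\omega_z=\delta_{Du(z)}$.
\end{proof}

\subsection{Optimality of the exponents}

It is enough to consider $N=1$. For $P=(E,B)\in\R^n\times\R^n$ we put
$$
\|P\|:=|E|+|B|^{\frac1{p-1}},\qquad d(P):=\min_{\nu\le\kappa\le L}|B-\kappa a(E)| .
$$
A {\it test field} is a map $(Du,B)$ with $u,B\in C_c^\infty(\R^n)$ and $\dv B=0$. If $\kappa(x)$ is a measurable choice of the minimizer in $d(Du,B)$, then $u$ solves~\eqref{stationary} with $|F|^{p-1}=d(Du,B)$.

A {\it splitting} replaces a Dirac mass by a measure with the same mass and barycenter, supported at two points $(E_1,B_1)$ and $(E_2,B_2)$ with $(E_1-E_2)\cdot(B_1-B_2)=0$. A {\it laminate} is a probability measure obtained from a Dirac mass by finitely many splittings. We use the following standard fact:
\begin{itemize}
\item[(L)] if $\omega$ is a laminate with barycenter $P$, then in every cube there are uniformly bounded test fields $P_k$, supported in the cube, such that the normalized distribution of $P+P_k$ converges weakly to $\omega$.
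\end{itemize}
Indeed, for one splitting in the direction $(\bar E,\bar B)$, choose a unit vector $e$ with $\bar E=|\bar E|e$ and $e\cdot\bar B=0$. Let $w=k^{-1}\eta(x)\chi(ke\cdot x)$, with $\eta$ a cut-off function and $\chi$ a smoothed periodic sawtooth function. Then
$$
\big(|\bar E|Dw,\ (e\cdot Dw)\bar B-(\bar B\cdot Dw)e\big)=\eta\,\chi'(ke\cdot x)\,(\bar E,\bar B)+O(1/k)
$$
is a test field. The general case follows by repeating this construction on small subcubes.

\begin{proof}[Proof of Theorem~\ref{thm_sharp}]
Let $m=\gamma/(p-1)$ and $r=\max\{\gamma,r_-\}$. Then $1\le\KK(r)\le L/\nu$, so we may assume that $\kappa_\pm=\kappa_\pm(r)\in[\nu,L]$.

\step{Step 1 - The staircase.} Fix a unit vector $e$ and identify $(X,Y)\in\R^2$ with $(Xe,Ye)$. Horizontal and vertical splittings in this plane are allowed. Let $\varsigma={\rm sign}(p-r)$ and $S(\tau)=(\tau,-\varsigma\tau^{p-1})$. For a large integer $k$, we split $S(k)$ horizontally into
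$$
\big(-\varsigma\kappa_+^{-\frac1{p-1}}k,\ -\varsigma k^{p-1}\big)\qquad\text{and}\qquad\big(k+1,\ -\varsigma k^{p-1}\big),
$$
and then the second point vertically into
$$
\big(k+1,\ \kappa_-(k+1)^{p-1}\big)\qquad\text{and}\qquad S(k+1).
$$
If $r>p$, this is possible because $\kappa_-<1<\kappa_+$. The first point in each display lies in $\{d=0\}$, and its first component is comparable to $k$ in modulus. Together, these two points receive the fraction $r/k+O(k^{-2})$ of the mass, since
$$
\frac1{1+\varsigma\kappa_+^{-1/(p-1)}}+\frac{p-1}{1+\varsigma\kappa_-}=\frac{r(r-p+1)}{2r-p}+\frac{r(r-1)}{2r-p}=r .
$$
Start from $S(k_0)$, with $k_0$ large and fixed, and stop at $S(k)$. We obtain a laminate $\omega_k$ whose mass at $S(k)$ is comparable to $k^{-r}$. The mass left in $\{d=0\}$ when splitting $S(i)$ is comparable to $i^{-r-1}$. Hence
\begin{equation}\label{stair}
\int d^m\dd\omega_k\le c\,k^{\gamma-r},\qquad
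\int|E|^\gamma\dd\omega_k\approx\int\|P\|^\gamma\dd\omega_k\approx\sum_{i=k_0}^{k}i^{\gamma-r-1}.
\end{equation}
By the scaling $(E,B)\mapsto(\tau E,\tau^{p-1}B)$ and by symmetry, the staircase can be started from any point $\pm S(\tau)$.

\step{Step 2 - The case $\gamma=r$.} Split the origin into the four points $(\pm k_0,\pm k_0^{p-1})$ and continue from $S(k_0)$. By~\eqref{stair}, $\int d^m$ stays bounded while $\int|E|^\gamma$ diverges. So (L) gives test fields with
\begin{equation}\label{ratio}
\int d(Du_j,B_j)^m\dx\Big/\int|Du_j|^\gamma\dx\longrightarrow0 .
\end{equation}

\step{Step 3 - The case $\gamma<r=r_-$.} We claim that for every $P$ and every $\eps>0$ there is a laminate $\omega$ with barycenter $P$ such that
\begin{equation}\label{claim}
\int d^m\dd\omega\le\eps,\qquad\int\|P'-P\|^\gamma\dd\omega(P')\le c\,d(P)\,\|P\|^{\gamma-p+1}.
\end{equation}
We first prove this for $P=(E,B)$ in a bounded set, with the last right-hand side replaced by $c$. In a plane containing $E$ and $B$, choose an orthonormal basis $e_1,e_2$ in which $\det(E,B)\le0$. The monic polynomial $\det(E+\tau e_1,B+\tau e_2)$ has bounded roots $\tau_1\le0\le\tau_2$. So one splitting reduces the problem to points $(Xe,Ye)$. Each such point lies on a horizontal or vertical segment of bounded length joining the curve $\{Y=\nu a(X)\}\subset\{d=0\}$ to the curve $\{Y=-a(X)\}$. From the endpoint on the second curve we start the staircase, and use~\eqref{stair} with $\gamma<r$.

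To get~\eqref{claim} we may assume, by scaling, that $\|P\|=1$, and then that $0<d:=d(P)<1$. Write $B=\kappa a(E)+d\,w$, with $|w|=1$ and $\kappa\in[\nu,L]$. Split $P$ into $(E,\kappa a(E))$ and $(E,\kappa a(E)+w)$, with weights $1-d$ and $d$. The first point contributes at most $d^m\le d$ to the second integral in~\eqref{claim}. To the second point we apply the previous case. This proves the claim.

Now split the origin into $(\pm e,0)$ and apply~\eqref{claim} to both points. By Jensen's inequality and (L), for every $\eps>0$ there is a test field $P_0=(Du_0,B_0)$ in the unit cube with
\begin{equation}\label{start}
\int|Du_0|^\gamma\dx\ge\frac12,\qquad\int\|P_0\|^\gamma\dx\le c,\qquad\int d(P_0)^m\dx\le\eps,
\end{equation}
where $c$ does not depend on $\eps$. In particular, \eqref{ratio} holds in this case too.

\step{Step 4 - Conclusion.} Take disjoint balls in $\Om$, with centers $x_j$ and small radii $\varrho_j$. We may assume that the test fields in~\eqref{ratio} are supported in the unit ball, and we set
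$$
\hat u_j(x)=\varrho_ju_j\Big(\frac{x-x_j}{\varrho_j}\Big),\qquad\hat B_j(x)=B_j\Big(\frac{x-x_j}{\varrho_j}\Big).
$$
On the $j$-th ball let $\kappa$ be a minimizer in $d(D\hat u_j,\hat B_j)$, and let $\kappa=\nu$ elsewhere. By~\eqref{ratio}, estimate~\eqref{CZ} fails for~\eqref{stationary}.

For~\eqref{problem} we use the pairs $(t\hat u_j,\ t^{p-1}\hat B_j+Y_j)$. Here the first component of $Y_j$ is the integral of $\hat u_j$ from $-\infty$ in the first variable, and the other components vanish, so that $\dv Y_j=\hat u_j$. The corresponding data satisfy $|F_j|^{p-1}\le t^{p-1}d(D\hat u_j,\hat B_j)+|Y_j|$, and $\int_\Om|Y_j|^m\dx\le C_j\varrho_j^{n+2m-1}$. If the radii are chosen small enough, this term is negligible with respect to $\int|D\hat u_j|^\gamma\dx=\varrho_j^n\int|Du_j|^\gamma\dx$, and \eqref{CZ} fails again.
\end{proof}

\subsection{Local very weak solutions}

\begin{proof}[Proof of Theorem~\ref{thm_vw}]
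\step{Step 1 - Regularity.} Assume that $u\in W^{1,s}_{\rm loc}(U)$ solves~\eqref{homog}, with $r_-\le s<r_+$. Let $\Om\Subset U$ be a ball, and take $0\le\eta\in C_c^\infty(\Om)$ with $\eta^{p-1}$ Lipschitz. Then
$$
\dv\big(\kappa\,a(\eta Du)\big)=\kappa\,a(Du)D(\eta^{p-1})=\dv Z
$$
for some $Z\in W^{1,s/(p-1)}(\Om)$, the gradient of a Newtonian potential. Hence $v=\eta u$ is a very weak solution to~\eqref{stationary}, with
$$
a(F)=\kappa\big(a(\eta Du+u\otimes D\eta)-a(\eta Du)\big)+Z .
$$
It follows that $|F|^{p-1}\le c|u|^{p-1}+c|u||Du|^{p-2}+|Z|$, where the second term appears only if $p>2$. By the Sobolev and H\"older inequalities, $F\in L^\gamma(\Om)$ for all finite $\gamma$ with $1/\gamma>1/s-1/(np_0)$. If moreover $r_-<\gamma<r_+$, Theorem~\ref{thm_main} gives $Dv\in L^\gamma(\Om)$, and so $u\in W^{1,\gamma}_{\rm loc}(U)$. Starting from $s=r_-$, we reach any $\gamma<r_+$ in finitely many steps.

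\step{Step 2 - Irregular solutions.} Let $p_0<\gamma<r_-$ and $m=\gamma/(p-1)$. By scaling, we may assume that $U$ contains the closed unit cube. Let $\eps_i=2^{-i}\eps$, and let $P_0$ be as in~\eqref{start}.

Suppose that $P_i$ is a test field in the unit cube with $\int d(P_i)^m\dx\le\eps_i$. Divide the cube into small cubes on which $P_i$ is nearly constant. On each of them, add a test field that realizes, by (L), the laminate~\eqref{claim} associated with the value of $P_i$ at the center. The bound in~\eqref{claim} controls the $\gamma$-th moments of these laminates uniformly. So, for a fine enough subdivision, we get a test field $P_{i+1}$ with $\int d(P_{i+1})^m\dx\le\eps_{i+1}$ and
\begin{align*}
\int\|P_{i+1}-P_i\|^\gamma\dx&\le c\int d(P_i)\|P_i\|^{\gamma-p+1}\dx+\eps_i\\
&\le c\,\eps_i^{\frac1m}\Big(\int\|P_i\|^\gamma\dx\Big)^{1-\frac1m}+\eps_i .
\end{align*}
For small $\eps$, induction shows that $\int\|P_i\|^\gamma\dx$ stays bounded. Thus $P_i$ converges in $L^\gamma\times L^m$ to a field $(Du,B)$, whose distance from $P_0$ tends to zero with $\eps$. By~\eqref{start} we may assume that $Du\not\equiv0$.

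We have $\dv B=0$ and $d(Du,B)=0$ a.e. Hence $u\in W^{1,\gamma}(U)$ is a nonzero, compactly supported solution to~\eqref{homog}, for a measurable $\kappa$ with values in $[\nu,L]$. If $u$ belonged to $W^{1,p}(U)$, testing with $u$ would give $Du=0$.
\end{proof}

\end{document}
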